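\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,enumitem,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Spectral Phase Transition Governs All Semidefinite Relaxations for High-Dimensional Nonconvex Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For generalized linear measurements such as those of phase retrieval, optimally designed spectral initialization correlates with the signal once the sampling ratio exceeds an explicit threshold. This threshold is conjectured to bind efficient algorithms in general, even when the signal is sparse and far fewer samples determine it. We prove that it binds semidefinite programming. Below the threshold, every semidefinite program of size $\exp(n^c)$, with an objective of degree $n^c$ in the sensing vectors, has a solution of relative accuracy $n^{-c}$ that is uncorrelated with the signal. Above it, the spectral method is a program of this kind all of whose accurate solutions are correlated with the signal. We also show that, below the threshold, every relaxation of a polynomial empirical risk of size $\exp(o(n^{2/5}))$ fits pure noise as well as the true signal fits real data. Both results are unconditional. They come from a general principle for Gaussian data: a lower bound against low-degree polynomials implies a lower bound against semidefinite programs. The main step is to approximate a smoothed positive semidefinite function by a positive semidefinite polynomial whose degree is polylogarithmic in both the matrix size and the inverse error.
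\end{abstract}

\section{Introduction}

Let $\xi\in\R^n$ be an unknown unit vector, and let $a_1,\dots,a_m$ be Gaussian sensing vectors. We observe
\begin{equation}\label{eq:model}
y_i\sim f(y\,\vert\,a_i^\top\xi),\qquad 1\le i\le m,
\end{equation}
in the regime $m/n\to\alpha$. The natural estimators solve
\begin{equation}\label{eq:erm}
\min_{x\in\cX}\ \frac1m\sum_{i=1}^m\ell(y_i,a_i^\top x),
\end{equation}
where the set $\cX$ encodes prior knowledge such as sparsity. This problem is usually nonconvex. One can lift it to a semidefinite program, as in PhaseLift \cite{CSV} and the sum-of-squares hierarchy. Or one can run a local method from the leading eigenvector of
\begin{equation}\label{eq:D}
D_m=\frac1m\sum_{i=1}^m\cT(y_i)\,a_ia_i^\top ,
\end{equation}
where $\cT$ is a preprocessing function.

Lu and Li \cite{LL} determined the limiting correlation of this eigenvector with $\xi$ and found a phase transition in $\alpha$. Mondelli and Montanari \cite{MM} optimized the transition point over $\cT$ (see also \cite{LAL}). With $s\sim\mathcal N(0,1)$ and $y\sim f(\cdot\,\vert\,s)$, the optimal value is given by
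\begin{equation}\label{eq:alphac}
1/\alpha_c=\E\big(\E[s^2\,\vert\,y]-1\big)^2 .
\end{equation}
For noiseless phase retrieval of an unstructured signal, no estimator at all works below $\alpha_c$ \cite{MM}. For other models, and for sparse signals, exhaustive search succeeds far below $\alpha_c$, and the spectral threshold is believed to be a computational one \cite{Barbier,CMW,ZJVM}.

The evidence for this belief concerns first-order methods \cite{CMW} and low-degree polynomials \cite{DPLB}. For the related spiked Wigner model, the power of polynomial estimators is now known very precisely \cite{ZLi,FJSW}. These results do not cover convex relaxations, which have been analyzed one at a time. Particular programs for sparse phase retrieval are treated in \cite{LV,Oymak}. Sum-of-squares lower bounds for Gaussian problems are obtained by pseudo-calibration \cite{BHKKMP}, followed by a long, problem-specific proof of positivity. They reach degree $n^\delta$ for the Sherrington--Kirkpatrick model \cite{GJJPR} and degree about $\sqrt{\log n}$ for non-Gaussian component analysis \cite{DKPP}. That low-degree lower bounds should imply sum-of-squares lower bounds in general is a conjecture of \cite{HKPRSS,RSS}. The lower bounds of Lee, Raghavendra and Steurer \cite{LRS} apply to arbitrary semidefinite programs, but concern worst-case instances.

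In this paper we show that $\alpha_c$ separates two phases for semidefinite programs as a class.

(a) When $\alpha<\alpha_c$, every program of size at most $\exp(n^c)$ has an accurate solution that is uncorrelated with $\xi$. The choice of loss, lifting and regularizer does not matter, and neither does sparsity of the signal at any fixed density.

(b) When $\alpha>\alpha_c$, the eigenvector problem for \eqref{eq:D} already succeeds.

\noindent The proof of (a) never examines the structure of the program. We show that, for Gaussian data, a semidefinite program is no more powerful than a polynomial whose degree is polynomial in the logarithm of its size, the degree of its objective and its inverse accuracy. Along the way we prove a form of the conjecture of \cite{HKPRSS,RSS}: after a little noise is added, pseudo-calibration over a Gaussian null model satisfies every semidefinite constraint of subexponential size, up to a negligible correction.

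Section~\ref{sec:results} states the results. Section~\ref{sec:proof} proves the general principle, Section~\ref{sec:phase} applies it to \eqref{eq:model}, and Section~\ref{sec:discussion} gives a further application and the limits of the results.

\emph{Notations}: $A$ is the matrix with rows $a_i^\top$, and $\gamma$ is the standard Gaussian measure on $\R^N$. In the applications, $N=mn$ and a point $Y\in\R^N$ is the matrix $A$. For a map $F$ from $\R^N$ to a space with a seminorm $\abs{\cdot}$, we write $\norm F_p=(\E_\gamma\abs F^p)^{1/p}$. For a map $C$ into symmetric matrices, $\norm C_{S_p}=(\E_\gamma\Tr\abs C^p)^{1/p}$. The cone of $r\times r$ positive semidefinite matrices is $\mathcal S_+^r$. The Ornstein--Uhlenbeck semigroup is
\[
U_tF(Y)=\E[F(Y_t)\,\vert\,Y],\qquad Y_t=e^{-t}Y+\sqrt{1-e^{-2t}}\,Y',
\]
where $Y'\sim\gamma$ is independent of $Y$. It is self-adjoint and multiplies Hermite polynomials of degree $j$ by $e^{-tj}$. On polynomials, this also defines $U_{-t}$.

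\section{Main Results}\label{sec:results}

\subsection{Technical Assumptions}

\begin{enumerate}[label={(A.\arabic*)}]
\item\label{a:1} The $a_i$ are i.i.d.\ $\mathcal N(0,I_n)$ and independent of $\xi$, and $m/n\to\alpha\in(0,\infty)$.
\item The $y_i$ are conditionally independent. The Markov kernel $f$ does not depend on $n$, and $\E[s\,\vert\,y]=0$.
\item\label{a:3} The signal is drawn from a prior on a set $\cX$ of unit vectors. For every $\theta<1$ there are $u_0,C>0$, independent of $n$, such that two independent draws satisfy
\[
\PP(\abs{\xi^\top\xi'}\ge u)\le Ce^{-\theta nu^2/2},\qquad 0\le u\le u_0 .
\]
\end{enumerate}

No density, smoothness or noise is required of $f$, and $\alpha_c=\infty$ is allowed. If $\E[s\,\vert\,y]\neq0$, a linear estimator correlates with $\xi$ at every $\alpha$, so there is no transition to study. Assumption~\ref{a:3} holds for the uniform prior on the sphere. By Chernoff bounds it also holds for $\xi=x/\norm x$, where $x$ has i.i.d.\ entries from a fixed bounded, centered, nonzero law. This includes binary signals and sparse signals of any fixed density.

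\subsection{Semidefinite Estimators}

A convex set has \emph{size} at most $r$ if it is an affine image of the intersection of $\mathcal S_+^r$ with an affine subspace. For cones we require the map and the subspace to be linear. A preimage of a point is called a \emph{lift} of it.

A \emph{program of size $r$ and degree $d$} is a problem
\begin{equation}\label{eq:program}
\max_{w\in\cK}\ \min_{v\in\cK'}\ v^\top M(A)\,w ,
\end{equation}
where $\cK,\cK'$ are nonempty compact convex sets of size at most $r$ and the entries of $M$ are polynomials of degree at most $d$. Its scale $\sigma$ is defined by
\[
\abs M=\max_{w\in\cK,\,v\in\cK'}\abs{v^\top Mw},\qquad \sigma^2=\E_\gamma\abs{M(A)}^2 .
\]
A point $w\in\cK$ is an \emph{$\varepsilon$-solution} if $\min_vv^\top M(A)w$ is within $\varepsilon\sigma$ of the optimum.

A \emph{semidefinite estimator} is such a program together with an $n\times n$ readout matrix $X(A,w)$, which estimates $\xi\xi^\top$. The readout is linear in $w$, polynomial of degree at most $d$ in $A$, and positive semidefinite for $w\in\cK$. It is normalized so that $\E_\gamma\max_{w\in\cK}\norm{X(A,w)}_F^2\le1$. Its performance is
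\[
\rho(\xi,w)=\xi^\top X(A,w)\,\xi ,
\]
which is the squared cosine similarity when $X=xx^\top$ for a unit vector $x$. The objects $\cK,\cK',M,X$ may depend on $f$, on the prior and, measurably, on $y_1,\dots,y_m$. They need not be efficiently computable.

\subsection{Main Results: The Phase Transition}

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ such that the following hold under \ref{a:1}--\ref{a:3}.
\begin{enumerate}
\item Let $\alpha<\alpha_c$. With probability tending to one, any given sequence of semidefinite estimators of size at most $\exp(n^c)$ and degree at most $n^c$ has an $n^{-c}$-solution $w$ with
\[
\rho(\xi,w)\le n^{-1/4}.
\]
\item Let $\alpha>\alpha_c$. There are a semidefinite estimator of size $n$ and degree $2$, and constants $\varepsilon,\rho_0>0$, such that with probability tending to one every $\varepsilon$-solution has $\rho(\xi,w)\ge\rho_0$.
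\end{enumerate}
\end{theorem}

The second part is the spectral method, and follows from \cite{LL,MM}. The first part is our contribution.

For direct relaxations of \eqref{eq:erm} we obtain an explicit exponent, with no reference to the scale $\sigma$. Let $\ell(y,\cdot)$ be a polynomial of degree at most $d$, with $d\ge2$ fixed, whose coefficients are functions of $y$ with finite fourth moments. Let $x^{(d)}$ be the vector of all monomials in $x$ of degree at most $d$. The objective in \eqref{eq:erm} is linear in $x^{(d)}$. A \emph{relaxation} is any convex set $\cK\supset\{x^{(d)}:x\in\cX\}$ that does not depend on $A$. Its \emph{value} is the infimum of this linear function over $\cK$.

\begin{theorem}\label{thm:relax}
Assume \ref{a:1}--\ref{a:3} and $\alpha<\alpha_c$. Take any sequence of relaxations of size $\exp(o(n^{2/5}))$, and fix $\varepsilon>0$.
\begin{enumerate}
\item If $A$ is replaced by a Gaussian matrix independent of the measurements, then with probability tending to one the value is at most $\E\,\ell(y,s)+\varepsilon$.
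\item If $\cX$ is the whole sphere, the same bound holds for the true data, even when the relaxation is restricted to points whose matrix of second moments annihilates $\xi$.
\end{enumerate}
\end{theorem}

Here $\E\,\ell(y,s)$ is the limiting risk of the true signal on the true data. The theorem covers, in particular, the sum-of-squares hierarchy up to degree $o(n^{2/5}/\log n)$.

The principle behind Theorem~\ref{thm:main} does not involve the model \eqref{eq:model}.

\begin{theorem}\label{thm:general}
There is a universal constant $K$ such that the following holds for all $N$ and all $\Delta\ge K$. Let $P$ be a law on $\R^N$ with finite moments such that
\begin{equation}\label{eq:lowdeg}
\abs{\E_P\,g}\le\Delta\norm g_2\quad\text{for all polynomials $g$ of degree at most }\Delta^K .
\end{equation}
For every program of size at most $e^\Delta$ and degree at most $\Delta$, there are a polynomial map $\tilde w$ and a polynomial $Z$, both of degree at most $\Delta^K$, such that:
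\begin{enumerate}
\item $Z(Y)\ge0$ and $\tilde w(Y)\in Z(Y)\,\cK$ for every $Y$, and $\norm{Z-1}_4\le e^{-\Delta^2}$;
\item with $P$-probability at least $1-1/\Delta$, we have $Z\ge1/2$ and $\tilde w/Z$ is a $(1/\Delta)$-solution.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:lowdeg} is the usual low-degree bound \cite{KWB}. It can hold when $P$ and $\gamma$ are mutually singular.

\subsection{Worked Examples}

\begin{example}[All spectral methods]
Let $\cK$ be the set of trace-one matrices in $\mathcal S_+^r$, and let $\cK'$ be a point. Then \eqref{eq:program} is the leading eigenvector problem for an arbitrary symmetric matrix with polynomial entries. Suppose that its top spectral gap is at least $n^{-c/2}\sigma$. Every $n^{-c}$-solution is then within $o(1)$, in trace norm, of the projector onto the leading eigenvector. So below $\alpha_c$ that eigenvector itself has $\rho\to0$, for any readout that does not depend on $A$.
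\end{example}

\begin{example}[Sparse phase retrieval]
For $y=s^2$ we have $\alpha_c=1/2$. A signal with $\delta n$ nonzero entries is determined by $O(\delta\log(1/\delta))\,n$ measurements \cite{EM}. Theorem~\ref{thm:main} shows that semidefinite estimators need $n/2$, however small the constant $\delta$ is. The inner minimum in \eqref{eq:program} accommodates penalties such as $\sum_i\abs{a_i^\top Xa_i-y_i}$ and $\sum_{j,k}\abs{X_{jk}}$. Penalized forms of PhaseLift and their sum-of-squares strengthenings are therefore covered.
\end{example}

\section{Proof of the General Principle}\label{sec:proof}

\subsection{Overview}

Under $\gamma$, an optimal solution remains nearly optimal when it is smoothed by $U_t$, and a smoothed function is close to a polynomial. This says nothing about $P$, under which the polynomial could be far from feasible. We construct approximations that are feasible at \emph{every} point of $\R^N$, for the program and for its dual. The duality gap is then bounded everywhere by polynomials of small norm, and \eqref{eq:lowdeg} applies.

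We use one scalar estimate, proved in the Appendix by the complex-analytic method of \cite{MN,EI}. For $p>2$ let
\[
\beta_p=\frac{\pi}{2\arccos(1-2/p)},\qquad\text{so that }\beta_4=\tfrac32\text{ and }\beta_8<\beta_{16}<4 .
\]

\begin{lemma}\label{lem:scalar}
For $p>2$ there is $c_p>0$ such that, for all $N$, all real $F\in L^p(\gamma)$, all $t\in(0,1]$ and all integers $k\ge0$, some polynomial $g$ of degree at most $k$ satisfies
\[
\norm{U_tF-g}_p\le\exp(-c_p\,k\,t^{\beta_p})\norm F_p .
\]
\end{lemma}

\subsection{Positive Polynomial Approximation}

The next proposition is the main step. Approximation of positive semidefinite functions by low-degree squares is also central in \cite{LRS}, where the degree grows polynomially in the inverse error. We need logarithmic dependence.

\begin{proposition}\label{prop:psd}
Let $p\ge2$, $t\in(0,1]$, $\delta\in(0,\frac12)$ and $L=\log(2r/\delta)$. For every $C:\R^N\to\mathcal S_+^r$ with $\norm C_{S_p}<\infty$, there is a polynomial map $S:\R^N\to\mathcal S_+^r$ with
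\[
\norm{U_tC-S}_{S_p}\le\delta\norm C_{S_p},\qquad \deg S\le K_p\,L\,(L/t)^{\beta_{2p}},
\]
where $K_p$ depends only on $p$.
\end{proposition}

\begin{IEEEproof}
Let $J=\lceil2\log_2(2/\delta)\rceil$ and $\tau=t/J$. Starting from $C_0=C$, define
\begin{equation}\label{eq:iteration}
\Psi_j=C_j^{1/2},\qquad \Phi_j=U_\tau\Psi_j,\qquad C_{j+1}=U_\tau C_j-\Phi_j^2 .
\end{equation}
Given $Y$, let $\Psi'$ and $\Psi''$ be independent copies of $\Psi_j(Y_\tau)$. Then
\[
C_{j+1}(Y)=\tfrac12\,\E\big[(\Psi'-\Psi'')^2\,\big\vert\,Y\big]\succeq0 ,
\]
so the iteration is well defined.

Since $-\Psi''\preceq\Psi'-\Psi''\preceq\Psi'$, Weyl's monotonicity principle, applied to the positive and the negative eigenvalues separately, gives
\[
\Tr\abs{\Psi'-\Psi''}^{2p}\le\Tr(\Psi')^{2p}+\Tr(\Psi'')^{2p}.
\]
By Jensen's inequality, $\E_\gamma\Tr C_{j+1}^p\le2^{1-p}\,\E_\gamma\Tr C_j^p$. As $p\ge2$,
\begin{equation}\label{eq:decay}
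\norm{C_j}_{S_p}\le2^{-j/2}\norm C_{S_p}.
\end{equation}
Apply $U_{(J-j-1)\tau}$ to the last identity in \eqref{eq:iteration} and sum over $j$. The sum telescopes to
\begin{equation}\label{eq:telescope}
U_tC=\sum_{j<J}U_{(J-j-1)\tau}\big[\Phi_j^2\big]+C_J .
\end{equation}

Let $\kappa=\delta/22$. We apply Lemma~\ref{lem:scalar} to each entry of $\Psi_j$, with exponent $2p$, time $\tau$ and relative error $\kappa/r^2$. This gives a symmetric polynomial matrix $R_j$, of degree $O_p(L\tau^{-\beta_{2p}})$, with
\[
\norm{R_j-\Phi_j}_{S_{2p}}\le\kappa\norm{\Psi_j}_{S_{2p}} .
\]
By H\"older's inequality, $\norm{R_j^2-\Phi_j^2}_{S_p}\le3\kappa\norm{\Psi_j}_{S_{2p}}^2=3\kappa\norm{C_j}_{S_p}$. Now set
\[
S=\sum_{j<J}U_{(J-j-1)\tau}\big[R_j^2\big].
\]
The semigroup preserves degrees and pointwise positivity, so $S$ has the required degree and is positive semidefinite everywhere. It also contracts $\norm\cdot_{S_p}$. By \eqref{eq:decay} and \eqref{eq:telescope}, the relative error is at most $2^{-J/2}+3\kappa/(1-2^{-1/2})\le\delta$.
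\end{IEEEproof}

\subsection{Polynomial Maps into Cones}

To handle linear constraints we rescale the lifts, in the spirit of \cite{BDP}.

\begin{lemma}\label{lem:scale}
Take finitely many $B_i\in\mathcal S_+^r$, not all zero. After restriction to the sum of their ranges and a common congruence, the identity is a convex combination of the $B_i$, and $\Tr B_i\le r$ for all $i$.
\end{lemma}

\begin{IEEEproof}
On the sum of the ranges, let $B_0$ maximize the determinant over the convex hull. Then $B_0\succ0$, and optimality gives $\Tr B_0^{-1}(B_i-B_0)\le0$. Replace $B_i$ by $B_0^{-1/2}B_iB_0^{-1/2}$.
\end{IEEEproof}

\begin{proposition}\label{prop:cone}
Let $\cC$ be a cone of size at most $r$ in a finite-dimensional space with any seminorm $\abs\cdot$. Let $F:\R^N\to\cC$ have coordinates in $L^8(\gamma)$. For $t\in(0,1]$ and $\delta\in(0,\frac12)$, there is a polynomial map $\tilde F:\R^N\to\cC$ with
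\[
\norm{\tilde F-U_tF}_4\le\delta\norm F_8,\qquad \deg\tilde F=O\big((\log(2r/\delta)/t)^5\big).
\]
\end{proposition}

\begin{IEEEproof}
By density and scaling, it is enough to achieve error $\delta/2$ when $F$ takes finitely many values and $\norm F_8=1$. Let $\lambda=1+\abs F$, so that $\norm\lambda_8\le2$. Write $F(Y)=\lambda(Y)f_{i(Y)}$, with finitely many $f_i\in\cC$ and $\abs{f_i}\le1$.

Let $\pi$ be the linear map that represents $\cC$, and choose lifts $B_i$ of the $f_i$. Rescale them by Lemma~\ref{lem:scale}, changing $\pi$ accordingly. Then $\abs{\pi(I)}\le1$, and $\pi$ maps every positive semidefinite matrix in the span of the $B_i$ into $\cC$.

Among the $B_i$, choose a basis $\{B_l\}$ of their span with maximal volume. It has at most $r^2$ elements. By Cramer's rule,
\[
B(Y):=\lambda(Y)B_{i(Y)}=\sum_lc_l(Y)B_l,\qquad\abs{c_l}\le\lambda .
\]
Applying $\pi$ gives $F=\sum_lc_lf_l$.

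Let $\kappa=\delta/(32r^4)$. Lemma~\ref{lem:scalar} gives polynomials $g_l$ with $\norm{g_l-U_tc_l}_8\le2\kappa$. Proposition~\ref{prop:psd} gives a polynomial $S\succeq0$ with $\norm{S-U_tB}_{S_8}\le2r\kappa$. Therefore $E=\sum_lg_lB_l-S$ satisfies $\norm E_{S_8}\le4r^3\kappa$. The polynomial
\[
\eta=\frac\delta4+\frac4\delta\norm E_F^2
\]
dominates the operator norm of $E$ at every point. Hence $\sum_lg_lB_l+\eta I=S+E+\eta I\succeq0$, and
\[
\tilde F=\sum_lg_lf_l+\eta\,\pi(I)
\]
takes values in $\cC$. Its error is at most $2r^2\kappa+\delta/4+64r^7\kappa^2/\delta\le\delta/2$. The degree bound follows from $\beta_{16}<4$.
\end{IEEEproof}

We apply this to two cones built from a compact convex set $\mathcal Q$ of size $r$. Both have size at most $r+1$ (compare \cite{GPT}).

The first is $\{\lambda(q,1):\lambda\ge0,\ q\in\mathcal Q\}$. To represent it, append $\lambda$ as a diagonal entry and homogenize the constraints. The lifts with $\lambda=0$ are recession directions, and they map to zero because $\mathcal Q$ is bounded.

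The second is the cone of nonnegative affine functions on $\mathcal Q$. After restriction to the sum of the ranges of all lifts, the defining affine space contains a positive definite matrix. By semidefinite duality, an affine function is then nonnegative on $\mathcal Q$ exactly when its pullback to this space has the form $B\mapsto\Tr(CB)+c_0$, with $C\succeq0$ and $c_0\ge0$. Being a pullback is a linear condition on $(C,c_0)$.

\subsection{Proof of Theorem~\ref{thm:general}}

The Appendix contains the proof of the following standard estimates.

\begin{lemma}\label{lem:poly}
Let $G$ be a polynomial map of degree at most $D$ into a seminormed space whose dimension, modulo the kernel of the seminorm, is at most $b$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\norm G_8\le\sqrt b\;7^{D/2}\norm G_2$.
\item $\E_P\abs G^2\le\Delta\,b\,\norm G_4^2$, if \eqref{eq:lowdeg} holds and $2D\le\Delta^K$.
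\item $(\E\abs{G(Y_t)-G(Y)}^2)^{1/2}\le D\sqrt{2t}\,\norm G_2$ for $Y\sim\gamma$.
\item $\norm{U_{-t}G-G}_2\le(e^{tD^2}-1)\norm G_2$.
\end{enumerate}
\end{lemma}

Every seminorm used below has $b\le e^{O(\Delta)}$. All implied constants are universal, and $\Delta$ is large. The case $\sigma=0$ is trivial, so let $\sigma=1$. Put $\mathcal Q=\cK\times\cK'$.

\emph{Step 1: a polynomial solution under $\gamma$.}
Let $(w^*,v^*)(Y)$ be a measurable choice of saddle point of \eqref{eq:program}. We apply Proposition~\ref{prop:cone} to $(w^*,v^*,1)$, in the first cone above, with $t_1=\Delta^{-10}$ and $\delta=e^{-\Delta^2}$. We use the norm, on the span of this cone, whose unit ball is the convex hull of $\pm(\mathcal Q\times\{1\})$. The result is a polynomial map of degree $\Delta^{O(1)}$,
\[
(\tilde w,\tilde v,Z)=U_{t_1}(w^*,v^*,1)+H,\qquad\norm H_4\le e^{-\Delta^2},
\]
with $Z\ge0$ and $(\tilde w,\tilde v)\in Z\mathcal Q$ everywhere. This proves the first assertion.

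For each $Y$, define an affine function $V(Y)$ on $\mathcal Q$ by
\[
V(Y)(w,v)=\tilde v(Y)^\top M(Y)\,w-v^\top M(Y)\,\tilde w(Y).
\]
Give affine functions on $\mathcal Q$ the supremum norm, and let $h(V)$ denote the maximum of $V$ over $\mathcal Q$. Then $h(V)\ge0$, and where $Z>0$ it equals $Z$ times the duality gap of $(\tilde w/Z,\tilde v/Z)$.

The saddle point property at $Y_{t_1}$ says that, for all $(w,v)\in\mathcal Q$,
\[
v^*(Y_{t_1})^\top M(Y_{t_1})\,w-v^\top M(Y_{t_1})\,w^*(Y_{t_1})\le0 .
\]
Replacing $M(Y_{t_1})$ by $M(Y)$ and averaging given $Y$, we get
\[
h(V)\le2\,\E\big[\abs{M(Y_{t_1})-M(Y)}\,\big\vert\,Y\big]+2\abs H\abs M .
\]
Also $\abs V\le2Z\abs M$. By parts (i) and (iii) of Lemma~\ref{lem:poly} and H\"older's inequality,
\begin{equation}\label{eq:gapnull}
\norm{h(V)}_2=O(\Delta^{-4}),\qquad\norm V_2\le3 .
\end{equation}

\emph{Step 2: a certificate valid everywhere.}
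Let $D=\max\{\Delta,\deg V\}$, $t_2=D^{-6}$ and $V'=U_{-t_2}V$. Lemma~\ref{lem:poly} and \eqref{eq:gapnull} give
\[
\norm{V'-V}_2=O(\Delta^{-4}),\qquad\norm{h(V')}_2=O(\Delta^{-4}),\qquad\norm{V'}_8\le e^{O(D)} .
\]
The map $F=h(V')-V'$ takes values in the cone of nonnegative affine functions on $\mathcal Q$, and
\[
U_{t_2}F=U_{t_2}[h(V')]-V .
\]
Apply Proposition~\ref{prop:cone} to $F$, and Lemma~\ref{lem:scalar} with $p=4$ to $h(V')$, both with time $t_2$ and relative error $e^{-D^2}$. We obtain polynomials $\tilde F$ and $g$ of degree $\Delta^{O(1)}$. The function $\tilde F(Y)$ is nonnegative on $\mathcal Q$ for every $Y$, and
\[
\norm g_2=O(\Delta^{-4}),\qquad\norm G_4\le e^{-D^2/2},\quad\text{where }G=g-V-\tilde F .
\]
Since $V=g-G-\tilde F$, we conclude that
\begin{equation}\label{eq:everywhere}
h(V(Y))\le g(Y)+\abs{G(Y)}\qquad\text{for every }Y\in\R^N .
\end{equation}

\emph{Step 3: transfer to $P$.}
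Choose $K$ so that all the degrees above are at most $\Delta^K/2$. By \eqref{eq:everywhere}, \eqref{eq:lowdeg} and Lemma~\ref{lem:poly}(ii),
\[
\E_P\,h(V)=O(\Delta^{-3}),\qquad\E_P(Z-1)^2\le\Delta e^{-2\Delta^2}.
\]
By Markov's inequality, $Z\ge1/2$ and $h(V)\le1/(2\Delta)$ outside an event of probability $O(\Delta^{-2})$. When both hold, the duality gap is at most $1/\Delta$, and $\tilde w/Z$ is a $(1/\Delta)$-solution. \hfill$\blacksquare$

\section{Sampling Ratios and Phase Transitions}\label{sec:phase}

\subsection{The Critical Sampling Ratio}

The value $\alpha_c$ enters through a low-degree calculation of a familiar kind \cite{KWB,BKW,DPLB}. Write $\mathbf y=(y_1,\dots,y_m)$. This vector is independent of $\xi$. Given $\mathbf y$ and $\xi$,
\begin{equation}\label{eq:planted}
a_i=s_i\xi+(I-\xi\xi^\top)g_i ,
\end{equation}
where the $g_i$ are standard Gaussian, $s_i$ has the law of $s$ given $y=y_i$, and all are independent.

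Let $h_j$ be the orthonormal Hermite polynomials, and set $c_j(y)=\E[h_j(s)\,\vert\,y]$ and $\lambda_j=\E\,c_j(y)^2$. When $\alpha<\alpha_c$,
\begin{equation}\label{eq:lambda}
\lambda_1=0,\qquad2\alpha\lambda_2=\alpha/\alpha_c<1,\qquad\lambda_j\le1\ \text{ for all }j .
\end{equation}
For a unit vector $x$ and an integer $k$, define
\[
L_x(A)=\sum_{j_1+\dots+j_m\le k}\ \prod_{i=1}^mc_{j_i}(y_i)\,h_{j_i}(a_i^\top x).
\]
Expanding in a Hermite basis adapted to $x$ shows that
\begin{equation}\label{eq:reproduce}
\E[g(A)\,\vert\,\mathbf y,\ \xi=x]=\E_\gamma[L_x\,g]\qquad\text{whenever }\deg g\le k .
\end{equation}
Let $\xi'$ be an independent copy of $\xi$, let $R=\xi^\top\xi'$, and put
\[
\Gamma(\mathbf y)^2=\E_{\xi,\xi'}\big[(1+nR^2)\,\abs{\E_\gamma L_\xi L_{\xi'}}\big].
\]
Apply the Cauchy--Schwarz inequality to $\E_\xi L_\xi$ and to $\E_\xi[\xi\xi^\top L_\xi]$. For scalar polynomials $g$ and matrix polynomials $F$ of degree at most $k$, we get
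\begin{equation}\label{eq:adv}
\abs{\E[g(A)\,\vert\,\mathbf y]}\le\Gamma\norm g_2,\qquad
\abs{\E[\xi^\top F(A)\xi\,\vert\,\mathbf y]}\le\frac{\Gamma}{\sqrt n}\norm F_{S_2}.
\end{equation}

\begin{lemma}\label{lem:lowdeg}
Under \ref{a:3} and \eqref{eq:lambda}, there is $c_0>0$ such that $\E\,\Gamma(\mathbf y)^2=O(1)$ for $k=\lfloor c_0n\rfloor$.
\end{lemma}

\begin{IEEEproof}
Let $\varphi(v)=\sum_j\lambda_jv^j$, and let $\varphi_k$ be the Taylor polynomial of $\varphi^m$ of degree $k$. Since $\E_\gamma\,h_j(a_i^\top\xi)h_l(a_i^\top\xi')=\delta_{jl}R^j$,
\[
\E\,\Gamma^2\le\E\big[(1+nR^2)\,\varphi_k(\abs R)\big].
\]
Choose $2\alpha\lambda_2<\theta_1<\theta_2<1$. We have $\varphi(v)\le1+\lambda_2v^2+v^3/(1-v)$. So there is $u>0$ such that, for large $n$ and $0\le v\le u$,
\[
\varphi_k(v)\le e^{\theta_1nv^2/2},\qquad\PP(\abs R\ge v)\le Ce^{-\theta_2nv^2/2}.
\]
The event $\abs R\le u$ therefore contributes $O(1)$. On its complement, $\varphi_k(\abs R)\le u^{-k}\varphi_k(u)$. The complement contributes at most $C(1+n)u^{-k}e^{-(\theta_2-\theta_1)nu^2/2}$, which tends to zero for small $c_0$.
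\end{IEEEproof}

We use this value of $k$ from now on.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\alpha<\alpha_c$. Take $c=\min\{1/8,1/(2K)\}$ and $\Delta=n^c$. By Lemma~\ref{lem:lowdeg}, $\Gamma(\mathbf y)\le\Delta$ with probability tending to one. Fix such a $\mathbf y$. Since $\Delta^K\le\sqrt n$, \eqref{eq:adv} shows that the conditional law of $A$ satisfies \eqref{eq:lowdeg}.

Take $\tilde w$ and $Z$ from Theorem~\ref{thm:general}, and set $F(A)=X(A,\tilde w(A))$. This is a positive semidefinite matrix polynomial of degree at most $2\sqrt n$, and $\norm{F(A)}_F\le Z\max_w\norm{X(A,w)}_F$. By Lemma~\ref{lem:poly}(i), the last maximum has $L^4(\gamma)$ norm at most $e^{O(\Delta)}$. Thus $\norm F_{S_2}\le1+e^{-\Delta^2+O(\Delta)}\le2$. By \eqref{eq:adv},
\[
\E[\xi^\top F(A)\xi\,\vert\,\mathbf y]\le2\Delta n^{-1/2}\le2n^{-3/8}.
\]
Where $Z>0$, we have $\xi^\top F\xi=Z\rho(\xi,\tilde w/Z)$. Markov's inequality and the second assertion of Theorem~\ref{thm:general} now prove the first part.

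For the second part we use \cite[Theorem 1]{LL}, as extended to signed preprocessing in \cite[Lemma 2]{MM}. Suppose that $z=\cT(y)$ takes finitely many values, the largest of which lies in $(0,1)$, and that
\begin{equation}\label{eq:spectral}
\E\frac{z(s^2-1)}{1-z}=\frac1\alpha>\E\frac{z^2}{(1-z)^2}.
\end{equation}
The cited result says that the top spectral gap of $D_m$, and the squared correlation of its leading eigenvector $x_1$ with $\xi$, converge in probability to positive limits.

Let $\alpha>\alpha_c$. By martingale convergence there is a finite quantization $\bar y$ of $y$ for which $q=\E[s^2\,\vert\,\bar y]-1$ satisfies $\alpha\E q^2>1$. Then $u=q/(\alpha\E q^2)$ is centered, nonzero and greater than $-1$. The choice $z=u/(1+u)$ has $z/(1-z)=u$ and satisfies \eqref{eq:spectral}.

Now maximize $\Tr(D_mw)$ over trace-one $w\in\mathcal S_+^n$, with readout $X=w$. Here $\sigma=O(1)$. Because of the spectral gap, every $\varepsilon$-solution satisfies $\norm{w-x_1x_1^\top}_F^2\le2(1-x_1^\top wx_1)=O(\varepsilon)$. Taking $\varepsilon$ small completes the proof. \hfill$\blacksquare$

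\subsection{Proof of Theorem~\ref{thm:relax}}

Rounding the prior to a $(1/n)$-net of $\cX$ preserves \ref{a:3}. We may therefore assume that it has finite support, with weights $p(x)$. In the first part, $A\sim\gamma$ is independent of $\mathbf y$. Write $\mathcal R_A(x)$ for the objective in \eqref{eq:erm}. For an independent standard normal $g$, put
\[
\ell_t=\E\,\ell\big(y,\ e^{-t}s+\sqrt{1-e^{-2t}}\,g\big),
\]
and fix $t\in(0,1]$ with $\ell_t\le\E\,\ell(y,s)+\varepsilon/2$.

For each $x$ in the support, let $B(x)$ be block diagonal with two blocks: a lift of $x^{(d)}\in\cK$, and the matrix $x^{(d)}x^{(d)\top}$. Its size $r$ satisfies $\log r=o(n^{2/5})$. By Lemma~\ref{lem:scale} we may assume that $\Tr B(x)\le r$ and $\sum_x\omega(x)B(x)=I$ for a probability vector $\omega$.

\emph{Step 1: pseudo-calibration is almost positive.}
Following \cite{BHKKMP}, but with added noise, define
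\[
\Lambda_0(A)=\sum_xp(x)L_x(A)B(x),\qquad\Lambda=U_t\Lambda_0 .
\]
Then $\norm{\Lambda_0}_{S_2}\le r\Gamma$. Let $\Lambda_-\succeq0$ be the negative part of $\Lambda$. We apply Proposition~\ref{prop:psd} to $\Lambda_-$ with exponent $2$. The degree bound is $O(L^{5/2}t^{-3/2})$, so for some $c_1>0$ we obtain a polynomial $S\succeq0$ of degree at most $k$, with relative error $\delta=\exp(-c_1n^{2/5})$.

By \eqref{eq:reproduce}, $\E_\gamma\Tr(\Lambda_0S)$ is the conditional expectation of $\Tr(B(\xi)S(A))$ in the model \eqref{eq:planted}. It is therefore nonnegative, and
\[
\norm{\Lambda_-}_{S_2}^2=-\E_\gamma\Tr(\Lambda_0\,U_t\Lambda_-)
\le\E_\gamma\Tr\big(\Lambda_0(S-U_t\Lambda_-)\big)\le\delta\,r\,\Gamma\,\norm{\Lambda_-}_{S_2}.
\]
So $\eta(A)=\norm{\Lambda_-(A)}_F$ satisfies
\begin{equation}\label{eq:eta}
\norm\eta_2\le\delta\,r\,\Gamma,\qquad\text{and }\delta r\to0 .
\end{equation}

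Define the signed weights
\[
\nu(x)=p(x)\,U_tL_x(A)+\eta(A)\,\omega(x).
\]
Then $\sum_x\nu(x)B(x)=\Lambda+\eta I\succeq0$. Their total mass is $Z+\eta$, where $Z=\sum_xp(x)U_tL_x$. When this mass is positive, the first block shows that
\[
w=(Z+\eta)^{-1}\sum_x\nu(x)\,x^{(d)}\in\cK .
\]
The second block shows that $\nu$ is nonnegative on squares of polynomials of degree at most $d$. In particular,
\[
Q=\sum_x\nu(x)\,(\mathcal R_A(x)-\ell_t)^2\ge0 .
\]
By the Cauchy--Schwarz inequality for $\nu$, the objective at $w$ is within $\sqrt{Q/(Z+\eta)}$ of $\ell_t$.

\emph{Step 2: $Q\to0$ in probability.}
By self-adjointness of $U_t$ and \eqref{eq:reproduce}, the first term of $\nu$ contributes
\[
\E\big[(\mathcal R_{A_t}(\xi)-\ell_t)^2\,\big\vert\,\mathbf y\big]
\]
to $\E_\gamma Q$. This expectation is taken in the model \eqref{eq:planted}, and $A_t$ is the noisy version of $A$. Its average over $\mathbf y$ is the variance of a mean of $m$ i.i.d.\ terms, which is $O(1/m)$. The second term of $\nu$ contributes at most $\norm\eta_2\max_x\norm{\mathcal R_A(x)-\ell_t}_4^2$. The last norm does not depend on the unit vector $x$, and it is bounded in probability over $\mathbf y$. The claim follows from \eqref{eq:eta}, Lemma~\ref{lem:lowdeg} and $Q\ge0$.

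\emph{Step 3: $Z$ is bounded away from zero in probability.}
Write $Z=U_{t/2}Z'$, with $Z'=\sum_xp(x)U_{t/2}L_x$. The argument of Step 1, with $r=1$ and time $t/2$, gives $\norm{Z'_-}_2=o(1)\,\Gamma$. Since $\E_\gamma Z'=1$ and $\norm{Z'}_2\le\Gamma$, the set $E=\{Z'\ge1/2\}$ has $\gamma(E)\ge1/(4\Gamma^2)$. Moreover,
\[
Z\ge\tfrac12U_{t/2}\mathbf 1_E-U_{t/2}Z'_- .
\]
Reverse hypercontractivity \cite{Borell,MORSS} states that, for any two sets $E$ and $E'$,
\[
\E_\gamma[\mathbf 1_{E'}\,U_{t/2}\mathbf 1_E]\ge\big(\gamma(E)\gamma(E')\big)^\kappa,\qquad\kappa=(1-e^{-t/2})^{-1}>1 .
\]
For $E'=\{U_{t/2}\mathbf 1_E\le u\}$ this gives $\gamma(E')^{\kappa-1}\le u\,(4\Gamma^2)^\kappa$. Since $\Gamma$ is bounded in probability, the claim follows.

The three steps prove the first part. For the second, condition on $\xi$. The restriction of $A$ to $\xi^\perp$ is independent of $\mathbf y$. Intersect $\cK$ with the affine hull of $\{x^{(d)}:\norm x=1,\ x\perp\xi\}$. This does not increase its size. On the intersection, the second moments annihilate $\xi$, and the objective involves only the restriction of $A$. Now apply the first part in dimension $n-1$, with the uniform prior. \hfill$\blacksquare$

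\section{Discussion}\label{sec:discussion}

We have shown that the transition point of optimal spectral initialization is also the transition point of semidefinite estimators of subexponential size. We close with one more consequence and with what remains open.

\emph{Other Gaussian problems.} The method needs only a low-degree bound as input. As an illustration, we extend the sum-of-squares lower bound of \cite{GJJPR} for the Sherrington--Kirkpatrick model to all semidefinite relaxations, using the reduction of \cite{BKW}. The true maximum in this model is about $1.526$.

\begin{corollary}
Let $W$ be a GOE matrix with limiting spectrum $[-2,2]$. Let $\cK$ be any fixed convex set of size $\exp(o(n^{2/5}))$ that contains $xx^\top$ for all $x\in\{\pm n^{-1/2}\}^n$. Then, for every $\varepsilon>0$, $\sup_{X\in\cK}\Tr(WX)\ge2-\varepsilon$ with probability tending to one.
\end{corollary}

\begin{IEEEproof}
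We may intersect $\cK$ with the trace-one positive semidefinite matrices. The proof of the first part of Theorem~\ref{thm:relax} uses the law of $(y,s)$ only through \eqref{eq:planted}, the finiteness of moments, and the conditions $\lambda_1=0$, $2\alpha\lambda_2<1$ and $\lambda_j\le1$. These hold for constant $y$, $s=0$ and any $\alpha<1$, because $h_1(0)=0$, $h_2(0)^2=1/2$ and $h_j(0)^2\le1$.

With the loss $\ell=s^2$, we obtain $X\in\cK$ such that $\Tr(A^\top AX)/m\to0$ in probability. The nonzero eigenvalues of $A^\top A/m$ are bounded away from zero, so all but $o(1)$ of the trace of $X$ lies on $\ker A$. This kernel is a uniformly random subspace of dimension $n-m$. We can couple it to equal the span of the top $n-m$ eigenvectors of $W$. Then $\Tr(WX)$ is at least the $(n-m)$th largest eigenvalue of $W$, up to $o(1)$. Finally, let $\alpha\uparrow1$.
\end{IEEEproof}

\emph{Accuracy.} Theorem~\ref{thm:main} rules out any guarantee that holds for all solutions of relative accuracy $n^{-c}$. It makes no claim about an exact optimizer that behaves differently from nearby solutions, or about arbitrary post-processing of a solution. Linear programming is P-complete, so some restriction of this kind is to be expected in an unconditional result.

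\emph{Size.} We have not optimized the constant $c$, and the proof gives a very small value. Lemma~\ref{lem:lowdeg} holds up to linear degree, which suggests that the true size bound is $\exp(\Omega(n))$. For Theorem~\ref{thm:relax}, this would follow if the degree in Proposition~\ref{prop:psd} could be made linear in $L$ for fixed $t$.

\emph{Above the threshold.} For $\alpha>\alpha_c$, we do not know the best correlation that semidefinite estimators can attain. The natural conjecture is that they cannot exceed approximate message passing with spectral initialization \cite{MV}.

\appendix

\subsection{Proof of Lemma~\ref{lem:scalar}}

By density we may take $F$ to be a polynomial. Then $U_\zeta F$ is entire in $\zeta$. Let $\theta=\arccos(1-2/p)$. A symmetric Markov semigroup is a contraction on complex $L^p$ throughout the sector $\abs{\arg\zeta}\le\theta$ \cite{LP}. Also, by Nelson's hypercontractivity theorem, $U_{t_0}$ is a contraction from $L^2$ to $L^p$ for $t_0=\frac12\log(p-1)$.

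Let $\phi(\zeta)$ be the class of $U_\zeta F$ in the quotient of $L^p$ by the polynomials of degree at most $k$. In the sector, $\norm{\phi(\zeta)}\le\norm F_p$. Let $R=(1+t_0)/\cos\theta$, and let $F^{>k}$ be the part of $F$ of Hermite degree above $k$. On the arc $\abs\zeta=R$ of the sector we have $\operatorname{Re}\zeta\ge1+t_0$, so
\[
\norm{\phi(\zeta)}\le\norm{U_{\zeta-t_0}F^{>k}}_2\le e^{-k}\norm F_p .
\]
The factor $\exp(k(\zeta/R)^{\beta_p})$ has modulus one on the two rays and modulus at most $e^k$ on the arc. The maximum principle, applied to its product with $\phi$, gives
\[
\norm{\phi(t)}\le\exp\big(-k(t/R)^{\beta_p}\big)\norm F_p .
\]
Take $g$ to be the real part of a best approximating polynomial. \hfill$\blacksquare$

\subsection{Proof of Lemma~\ref{lem:poly}}

John's theorem gives a quadratic form $q$ with $\abs\cdot^2\le q\le b\abs\cdot^2$. Write $q(G)=\sum_jG_j^2$, with scalar polynomials $G_j$ of degree at most $D$. Hypercontractivity gives $\norm{q(G)}_4\le\sum_j\norm{G_j}_8^2\le7^D\,\E_\gamma q(G)$, which proves (i). Applying \eqref{eq:lowdeg} to $q(G)$ proves (ii).

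For the rest, consider $\vartheta\mapsto G(Y\cos\vartheta+Y'\sin\vartheta)$ as a map into vector-valued $L^2(\gamma\otimes\gamma)$. It is a trigonometric polynomial of degree at most $D$, with constant norm $\norm G_2$. Bernstein's inequality, applied after composing with a linear functional, bounds its first two derivatives by $D\norm G_2$ and $D^2\norm G_2$. The first bound and $\arccos e^{-t}\le\sqrt{2t}$ give (iii).

Averaging the second derivative at $\vartheta=0$ over $Y'$ gives the generator of the semigroup applied to $G$. The generator therefore has norm at most $D^2$ on polynomial maps of degree at most $D$. Summing the exponential series gives (iv). \hfill$\blacksquare$

\end{document}
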